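# A singly exponential bound on Pachner moves for knot and link exteriors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Any two triangulations of the exterior of a non-split link, with $n$ tetrahedra in total, are related by at most $2^{n^C}$ Pachner moves, where $C$ is an absolute constant. The best previous bound was a tower of exponentials of exponential height. We deduce a triply exponential bound on Reidemeister moves that is independent of the link.

## 1. Introduction

Triangulations need not be simplicial, and Pachner moves include boundary moves, as in [M2] and [CL, §2].

**Previous results.** Mijatović [M2] proved that two triangulations of a knot exterior, with $p$ and $q$ tetrahedra, are related by at most
$$e^{2^{200p}}(p)+e^{2^{200q}}(q)$$
Pachner moves, where $e^k$ is the $k$-fold iterate of $x\mapsto 2^x$. Coward and Lackenby [CL] proved a version relative to the boundary for non-split links, with towers of heights $2^{162p}$ and $2^{162q}$. They deduced a bound on Reidemeister moves that is again a tower of exponential height. To my knowledge these are the best bounds that hold uniformly over all knots.

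Better bounds are known in restricted settings.

- For $S^3$, $2^{O(n^2)}$ Pachner moves suffice [M1].
- Kalelkar and Raghunath [KR] treat geometric ideal triangulations with a lower bound on the dihedral angles.
- Lackenby [L] gives a polynomial bound on Reidemeister moves for each fixed link type. Its degree and coefficients depend on the link.

Kuperberg [Ku] solves the homeomorphism problem in elementary time, but his method does not bound the number of moves.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $P$ and $Q$ be triangulations of the exterior $M$ of a non-split link in $S^3$, with $p$ and $q$ tetrahedra.*

*(a) At most $2^{(p+q)^C}$ Pachner moves take $P$ to $h(Q)$, for some orientation-preserving homeomorphism $h$. Up to isotopy, $h$ preserves each JSJ piece and is the identity on the hyperbolic pieces.*

*(b) If $P$ and $Q$ agree on $\partial M$, the moves can be taken to be interior, and $h$ to be the identity on $\partial M$.*

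**Corollary 2.** *Two connected diagrams of a non-split link, with at most $n\ge 2$ crossings in total, are related by at most $2^{2^{2^{n^{C'}}}}$ Reidemeister moves, where $C'$ is absolute.*

Indeed, [CL, Theorem 1.4] turns a bound $F(p,q)$ as in (b) into the bound $e^2\big(400(F(2^{14}n,2^{14}n)+2^{16}n)\big)$ on Reidemeister moves. I have not computed $C$, and I make no claim about the other Haken manifolds treated in [M2].

**Method.** As in [M2], we cut along closed surfaces and then along a surface that is not a fibre. As in the work of Haken and Matveev [Ma] and of Cooper and Long [CoL], we follow subsurfaces through the complementary $I$-bundles. This takes exponentially many steps. The new point is that their costs can be made to add.

Our surfaces can have exponential genus, so we need two-dimensional estimates that are polynomial in the genus (§3). These use Hatcher's surgery of arcs [H], a counting argument adapted from Erickson and Nayyeri [EN] (compare [LY]), and Mosher's quasi-isometric section [Mo]. The treatment of parallel normal discs in §5 follows ideas of Kneser, King and Lackenby.

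**Conventions.** All 3-manifolds are compact PL submanifolds of $S^3$. The constants in $O(\cdot)$ and $\mathrm{poly}(\cdot)$ are absolute. In particular, they do not depend on any genus.

## 2. Cellulations

A *cellulation* of a compact surface is a finite graph that contains the boundary and whose complementary regions are discs. A cellulation of a 3-manifold presents it as a collection of balls with cellulated boundaries, glued along pairs of faces. The *size* is the total number of sides of faces. A *product cellulation* of an $I$-bundle is the preimage of a cellulation of its base.

A *refinement* is obtained by repeatedly doing one of the following:

- subdividing an edge;
- cutting a face along an arc between two corners;
- cutting a ball along a disc bounded by a simple edge cycle.

A *chain* is a sequence of cellulations in which consecutive terms differ by an isotopy, or by a refinement in either direction. Its *cost* is the sum of their sizes. We write $C\sim_s C'$ if a chain of cost at most $s$ joins $C$ to $C'$. A chain is *rel $F$* if it changes nothing on $F$. A chain on a 3-manifold restricts to a chain on its boundary.

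Simplicial discs and 2-spheres are shellable, so a cone on one refines a single ball. Hence every cellulation has a simplicial refinement of linear size, and an interior Pachner move is a chain of linear cost.

If $G\subset G'$ are cellulations of a surface, the second barycentric subdivision of $G'$ refines both. So we may pass between $G$ and $G'$, or between the product cellulations over them, at linear cost.

**Lemma 2.1.** *If $P\sim_s Q$ are triangulations, then $\mathrm{poly}(s)$ Pachner moves take $P$ to a triangulation isotopic to $Q$. Only interior moves are needed if the chain is rel boundary and the boundary edges never form a loop or a double edge on an individual ball.*

*Proof* (the method of [M1]). Turn a cellulation into a triangulation by triangulating its faces and coning its balls. Two triangulations of a polygon with the same boundary differ by polynomially many two-dimensional Pachner moves. Each of these is realised by $O(1)$ moves in the adjacent cones. This deals with the choices made, and with cutting a face.

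To subdivide an edge, first cone the adjacent faces, so that the tetrahedra around the edge are distinct. Make a 1–4 move, carry the new vertex around the edge by 2–3 moves, and finish with a 3–2 move. For a boundary edge, start by attaching a tetrahedron and finish by removing one.

To cut a ball with cone point $c$, subdivide its boundary to be simplicial. Under the last hypothesis of the lemma, this does not affect the boundary of the manifold. The given cycle divides the sphere into discs $H_1$ and $H_2$. A shelling of $H_i$ replaces $c*H_i$ by the cone on its boundary, with one move per triangle. The cutting disc is $c*\partial H_1$. ∎

**Lemma 2.2.** *Let $F$ be a union of components of $\partial N$. Let $C^+$ be obtained from a cellulation $C$ of $N$ by attaching the collar $(C|F)\times I$. Then a chain rel $F$ of polynomial cost joins $C$ to $C^+$.*

*Proof.* Push a copy of each cell $c$ of $F$ into $N$, carrying the interior cells along. Treat faces first, then edges, then vertices. The result is $C^+$.

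For a face, the push is a single cut. For an edge or vertex, it alters the cellulation only inside a ball that meets $F$ in $c$ alone. The boundary of this ball cuts the 3-cells along discs. Inside it, both before and after the push, the cellulation is a cone or the suspension of a cone. So it has a refinement in common with a single cell. ∎

A *movie* on a closed surface $F$ is a sequence $G_0,\dots,G_m$ of cellulations, called *frames*, with steps of two kinds.

- In an *overlay step*, $G_{j-1}\cup G_j$ is a cellulation.
- In a *homeomorphism step*, we are given $f$ isotopic to the identity with $f(G_{j-1})=G_j$.

Stack the layers $G_j\times I$, gluing along a floor cellulated by $G_{j-1}\cup G_j$ in the first case and by $f$ in the second. This gives a cellulation of $F\times I$, whose size we call the size of the movie.

After attaching a collar, we can add a frame by splitting off a new outermost or innermost layer and changing its walls. This gives two facts, each with polynomial cost.

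**(2.3)** A chain that starts at $C|F$ extends to a chain that starts at $C$.

**(2.4)** A chain from $C$ to $C'$ yields a chain rel $F$ from $C$ to $C'$ with a movie attached as a collar.

## 3. Surfaces

### Twisting

Let $\alpha$ be a non-peripheral simple closed curve in an oriented hyperbolic surface, and let $b,c$ be simple curves or arcs crossing it. Let $\mathrm{tw}_\alpha(b,c)$ be the algebraic intersection number of lifts of $b$ and $c$ that join the two ends of the annular cover of $\alpha$. On a torus, we use the once-punctured torus.

The following are standard, up to an absolute additive error (see [MM, §2.4]). Twisting is well defined and additive. It changes sign with the orientation. It can be computed in any subsurface in which $\alpha$ is non-peripheral. Moreover
$$|\mathrm{tw}_\alpha(b,c)|\le i(b,c)+O(1),\qquad \mathrm{tw}_\alpha(b,tb)=k+O(1),\tag{T1}$$
where $t$ is a multitwist about a multicurve containing $\alpha$, with exponent $k$ on $\alpha$.

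Every cellulation $G$ of size $s$ has a *marking* $m(G)$. This is a filling family of simple closed curves, homotopic to edge loops of total length $\mathrm{poly}(s)$. To find one, reduce $G$ to a single polygon and take the simple curves that cross it at most twice. There is also a pants decomposition of polynomial length [CHM].

If $G\sim_s G'$, then for every multicurve $c$ and every $\alpha$,
$$i(c,m(G'))\le 2^{\mathrm{poly}(s)}\,(i(c,m(G))+1),\qquad |\mathrm{tw}_\alpha(m(G),m(G'))|\le \mathrm{poly}(s).\tag{T2}$$
Indeed, markings of consecutive terms of the chain meet $\mathrm{poly}(s)$ times. This gives the second bound. It also gives the first, because two simple geodesic segments in a complementary region of a marking meet $O(1)$ times.

### Surgery of arcs

Let $\Sigma$ be a connected punctured hyperbolic surface, possibly non-orientable, and let $E=3|\chi(\Sigma)|$. An *arc system* is a set of disjoint simple geodesics between punctures. It is *filling* if its complementary regions are discs.

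Let $\mathrm{wind}(A,A')$ be the largest number of intersections between a lift of an arc of $A$ and a lift of an arc of $A'$, in the annular cover of any two-sided simple closed curve. A lift that does not join the two ends of the cover cuts off a convex half-plane, and so meets any other lift at most twice. Thus wind equals the maximum of $|\mathrm{tw}_\alpha|$, up to $O(1)$.

Let $a$ be an oriented arc and $x\in a$. Cut $A$ at its crossings with $a$ that precede $x$, slide the new ends back along $a$ to its initial puncture, and straighten. Call the resulting arc system $A(x)$.

**Lemma 3.1.** *Let $A$ be filling.*

1. *Each $A(x)$ is filling. When $A(x)$ changes, the old and new systems are disjoint. Eventually $A(x)$ is disjoint from $a$.*
2. *We have $i(A(x),A'(x))\le i(A,A')$. If $a$ belongs to an arc system $\tau$, then $\mathrm{wind}(A(x),\tau)\le \mathrm{wind}(A,\tau)$.*
3. *The system $A(x)$ changes at most $\mathrm{poly}\big(E,\ \log(2+i(A,a)),\ \mathrm{wind}(A,a)\big)$ times.*

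*Proof.* Each cut replaces one side of a triangle by the other two, which gives (1). The new arcs are subarcs of the old ones, extended along $a$ without new crossings. This gives (2).

For (3), extend $A$ to an ideal triangulation $\sigma$. Then $N=i(\sigma,a)$ is $O(E(i(A,a)+1))$, and $\mathrm{wind}(\sigma,a)\le \mathrm{wind}(A,a)+O(1)$.

The cut pieces of $\sigma$ fall into *bands* of parallel arcs. The *multiplicity* of a band is its number of pieces, which is at most $E+N$. The pieces form no bigons with the rest of $a$. So $a$ crosses a whole band at a time, and we call this a *passage*. During a passage, $A(x)$ changes at most twice. It therefore suffices to count passages.

After the first passage there are $E-1$ bands. They cut $\Sigma$ into triangles and one quadrilateral, and $a$ starts at a corner of the quadrilateral. The next passage is through one of the two far sides, $g$. Let $l$ be the near side adjacent to $g$, and call it the *pivot*.

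The band $g$ is cut into a band parallel to $l$ and a band parallel to a diagonal. Both cross the rest of $a$ fewer times than $g$ did, so $g\ne l$. Thus the multiplicity of $g$ is added to that of $l$, and $g$ is replaced by the diagonal with the same multiplicity. The next pivot is either $l$ again or this diagonal. A *run* is a maximal sequence of passages in which the pivot is kept.

*There are few runs.* Suppose there are $R$ runs, and let $x_j$ be the multiplicity of the pivot at the start of the $j$th. At the end of that run its multiplicity is at least $x_j+x_{j+1}$. So the run multiplies the product of all multiplicities by at least
$$1+x_{j+1}/x_j\ge 2\sqrt{x_{j+1}/x_j}.$$
Hence $2^{R-1}\sqrt{x_R/x_1}\le (E+N)^E$, and $R=O(E\log(E+N))$.

*Runs are short.* Each passage slides one arc-end along $l$, from its far end to its near end. If $l$ is not a two-sided loop, the supply of ends is exhausted within $2E$ passages. Otherwise the ends on one side of $l$ are permuted cyclically.

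Bands other than the pivot keep their ordered lists of co-oriented edges of $\sigma$. So a run of length $2Ek$ gives a subword $u^k$ in the cutting sequence of $a$ with respect to $\sigma$. Take $u$ primitive, and let $\alpha$ be the closed curve it defines.

If $k\ge3$, then $\alpha$ is simple. To see this, note that two distinct lifts of $\alpha$ to $\mathbb H^2$ cross fewer than $|u|$ common edges. If they crossed each other, then two lifts of $a$ that follow them along this overlap, and one edge further at each end, would also cross.

Pass to the annular cover of $\alpha$, or of the boundary of its neighbourhood if it is one-sided. There a lift of $a$ meets a lift of an edge at least $\lfloor k/2\rfloor$ times. Hence $k\le 2\,\mathrm{wind}(\sigma,a)+O(1)$. ∎

Applying the lemma to each edge of $\tau$ in turn gives the following.

**Corollary 3.2.** *Ideal triangulations $\sigma$ and $\tau$ are joined by a sequence of $\mathrm{poly}\big(E,\log(2+i(\sigma,\tau)),\mathrm{wind}(\sigma,\tau)\big)$ filling arc systems, in which consecutive systems are disjoint.*

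### Closed movies

**Proposition 3.3.** *Let $F$ be closed, orientable and connected, of positive genus. Consider the cellulation of $F\times I$ given by a movie of size $s$ with $G_m=G_0$. A chain of cost $\mathrm{poly}(s)$, rel both ends, joins it to the image of $G_0\times I$ under a homeomorphism fixing both ends.*

*Proof.* The following operations have polynomial cost, provided the unions of graphs involved have polynomial size.

(a) *Insert or delete a frame between overlay steps.* Refine the layers concerned to the union of the three frames, and remove the floors between them.

(b) *Compose homeomorphism steps, move one past an overlay step, or drop one that preserves every oriented cell of its frame.* Apart from redundant floors, the cellulation is unchanged up to isomorphism rel ends.

(c) *If $f$ is supported in a disc $\Delta$, exchange the overlay step from $G$ to $f(G)$ with the homeomorphism step $f$.* After we add the wall $\partial\Delta\times I$, the two cellulations agree outside $\Delta\times I$. Inside it, each reduces to a single cell.

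*Step 1: fixing a base point.* By (a) and (b), assume that consecutive frames $G_0,\dots,G_m$ are nested, and are followed by a single homeomorphism step $f$ back to $G_0$.

Suppose the genus $g$ is at least 2. Each lifted graph $\tilde G_j$ is quasi-isometric to $\mathbb H^2$ with constants $\mathrm{poly}(s)$, since deleting and contracting edges reduces it to the tiling by regular $4g$-gons. The inclusions between consecutive lifted graphs are also $\mathrm{poly}(s)$-quasi-isometries.

Fix three points on the circle at infinity, and let $\tilde p_j$ be a vertex that is a coarse centre of this triple in $\tilde G_j$. The constants in the Morse lemma are polynomial. So $\tilde p_{j-1}$ and $\tilde p_j$ are joined by an edge path of length $\mathrm{poly}(s)$ in the larger graph. The lift $\tilde f$ that commutes with the deck group fixes the circle at infinity, so we may take $\tilde f(\tilde p_m)=\tilde p_0$. On a torus, choose any vertices $p_j$ with $f(p_m)=p_0$, and join them by shortest paths.

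Let a marked vertex walk along these paths. To move it from $p$ to an adjacent vertex $p'$ of a frame $G$, take a disc-supported homeomorphism $\phi$ with $\phi(p')=p$. By (c), insert the overlay step from $G$ to $\phi(G)$, followed by the homeomorphism step $\phi^{-1}$.

Now move all homeomorphism steps to the end. All frames share a vertex $v$. The final homeomorphism acts trivially on $\pi_1(F,v)$, so it is isotopic to the identity rel $v$.

*Step 2: straightening.* In each frame, contract a spanning tree to $v$ and discard trivial and repeated loops. This gives a filling arc system in $F-v$ that runs near the frame. By (a), we may use these systems as frames. Complete the first one to an ideal triangulation.

At each overlay step, remove innermost bigons and half-bigons and identify parallel arcs, using (a) and (c). By (b), all frames are now geodesic for one fixed hyperbolic metric on $F-v$. Each remaining homeomorphism step is isotopic to the identity rel $v$ and preserves a geodesic arc system, so it can be dropped.

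We obtain a loop $A_0,\dots,A_m=A_0$ of filling arc systems with $i(A_{j-1},A_j)\le r$, where $m,r\le\mathrm{poly}(s)$.

*Step 3: contracting.* Let $a$ be an edge of $A_0$. Then
$$i(A_j,a)\le (i(A_{j-1},a)+1)(r+E),\qquad \mathrm{wind}(A_j,a)\le \mathrm{wind}(A_{j-1},a)+r+O(1).$$
So $\log(2+i(A_j,a))$ and $\mathrm{wind}(A_j,a)$ are at most $\mathrm{poly}(s)$.

Let $x$ travel along $a$. By Lemma 3.1, the loop $(A_j(x))_j$ changes $\mathrm{poly}(s)$ times, and each change is realised by (a). The bounds $m$ and $r$ are preserved, and $A_0$ does not move.

Repeat this for each edge of $A_0$. At the end, every frame is contained in $A_0$, and (a) removes them all. ∎

**Corollary 3.4.** *Let $C\sim_s C'$ be cellulations of $N$ that agree on a union $F$ of boundary components of positive genus. Then a chain rel $F$ of cost $\mathrm{poly}(s)$ joins $C$ to $g(C')$, where $g$ fixes $F$ and is freely isotopic to the identity. The same holds if $N$ is a ball, $F=\partial N$ is simplicial, and $C'$ is a single cell.*

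*Proof.* Apply (2.4), Proposition 3.3 and Lemma 2.2. Up to isotopy $g$ is supported in the collar, so it is isotopic to the identity.

For a ball, apply (2.4) and make the frames simplicial. Then absorb the prisms of the collar into the central cell one at a time, working outwards. Each meets that cell in a disc. ∎

If $C$ and $C'$ are triangulations and $F=\partial N$ has no spheres, this chain satisfies the last hypothesis of Lemma 2.1. The balls that contain boundary edges are only tetrahedra, prisms over boundary triangles, and the cells used in Lemma 2.2.

### Cheap curves

Call a multicurve $c$ *$T$-cheap* for $G$ if
$$i(c,m(G))\le 2^T\quad\text{and}\quad|\mathrm{tw}_\alpha(c,m(G))|\le T\text{ for every }\alpha\text{ crossing }c.$$
If $G$ has size at most $s$, each of the following operations increases $T$ by at most an *additive* $\mathrm{poly}(s)$.

**(C1)** Replace $G$ by $G'\sim_s G$. This is (T2).

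**(C2)** Pass in either direction between a surface and an essential subsurface $\Phi$ that is a subcomplex and contains $c$. The two markings meet each other and $\partial\Phi$ polynomially often, which controls intersection numbers. If $\alpha$ crosses both $c$ and $\partial\Phi$, compare $c$ and $m(G)$ with $\partial\Phi$ using (T1). Otherwise compute the twisting in $\Phi$.

**(C3)** Take a disjoint union of $O(s)$ multicurves that are $T$-cheap.

**(C4)** Suppose that $\partial Z$ and $c$ are $T$-cheap, where $Z$ is an essential subsurface other than an annulus or a pair of pants. Suppose $c$ cannot be isotoped off $Z$. Form a non-peripheral curve $c'\subset Z$, either as a component of $c$, or as a boundary curve of a neighbourhood of $\partial Z\cup\delta$, where $\delta$ is an essential arc of $c\cap Z$.

The curve $c'$ does not depend on $G$. Its intersection with the marking is at most twice that of $c\cup\partial Z$. A curve $\alpha$ crossing $c'$ either crosses $\partial Z$, or lies in $Z$ and crosses $\delta$. Since $c'$ is disjoint from both $\partial Z$ and $\delta$, the twisting bound follows.

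**Lemma 3.5.** *Let $\Phi$ be orientable, with non-empty boundary and $\chi(\Phi)\le0$. Let $\mu$ be a pants decomposition, empty if $\Phi$ is an annulus. There is a cellulation $G_\mu\supset\mu$, of size polynomial in $|\chi(\Phi)|$, with the following property.*

*If $G$ has size at most $T$ and $\mu$ is $T$-cheap for $G$, then $G\sim_{\mathrm{poly}(T)}t(G_\mu)$ for some multitwist $t$ about $\mu\cup\partial\Phi$. The isotopies in the chain fix $\partial\Phi$.*

*Proof.* For an annulus, delete all interior edges except one spanning path.

Otherwise regard the boundary circles as punctures. Choose an ideal triangulation $\tau$ that meets $\mu$ polynomially often, and let $G_\mu=\tau\cup\mu\cup\partial\Phi$. Choose an ideal triangulation $\sigma$ that meets $G$ polynomially often.

Put $\sigma$ and $\tau$ in Dehn–Thurston position with respect to $\mu$. Choose $t$ so that any two segments of $\sigma$ and $t\tau$, in a pair of pants or in an annulus about $\mu$, meet $O(1)$ times. Then $i(\sigma,t\tau)\le 2^T\mathrm{poly}(T)$, and the twisting about each component of $\mu$ is $O(1)$.

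Any other $\alpha$ crosses $\mu$, and then
$$|\mathrm{tw}_\alpha(\sigma,t\tau)|\le|\mathrm{tw}_\alpha(\sigma,\mu)|+i(\mu,\tau)+O(1)\le\mathrm{poly}(T).$$
Corollary 3.2 now gives a chain. Its isotopies can be made to fix $\partial\Phi$, at the price of boundary twists and of rotating each collar by less than a full turn. Absorb the twists into $t$. The rotations have polynomial cost. ∎

## 4. Gluing

A *partition* of $X$ is a 2-complex $K\supset\partial X$ made of disjoint *circles* and of *sheets*. A sheet is a compact connected orientable surface with $\chi\le0$ and embedded interior. Each of its boundary components is attached homeomorphically to a circle. The *pieces* are the components of $X$ cut along $K$.

Let $P$ and $Q$ be cellulations of size at most $s$ in which the sheets and circles are subcomplexes. Suppose that each piece $Y$ is designated as one of the following.

- A *rigid piece*: $P|Y\sim_s Q|Y$.
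- A *bundle piece*: $Y$ is an $I$-bundle over a surface with $\chi<0$, and each of $P|Y$ and $Q|Y$ is $\sim_s$ a product cellulation.

A bundle piece has an orientation-reversing involution $\iota$ that reflects each fibre and preserves product cellulations.

**Proposition 4.1.** *Suppose that every closed sheet borders a rigid piece. Suppose that the sheets with $\chi<0$ have a pants decomposition $\mu$ that is $s$-cheap for both $P$ and $Q$. Then $P\sim_{\mathrm{poly}(s)}h(Q)$, where $h$ restricts to a multitwist on $K$ and is isotopic to the identity on each rigid piece.*

*If also $P|\partial X\sim_sQ|\partial X$, then $h|\partial X$ can be taken isotopic to the identity.*

On a sheet that borders a rigid piece, the hypothesis on $\mu$ holds automatically, with $\mathrm{poly}(s)$ in place of $s$. Take a short pants decomposition for $P$ and use (C1) and (C2).

*Proof.* In this proof, "bounded" means at most $\mathrm{poly}(s)$, and $\approx$ means $\sim_{\mathrm{poly}(s)}$.

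*Step 1: the sheets.* By Lemma 3.5, $P|K\approx u(Q|K)$ for a multitwist $u$ about $\mu$ and the peripheral curves of the sheets. On closed sheets we can take $u$ trivial, by rigidity. The same lemma shows that a multitwist about these curves, with bounded exponents and trivial on closed sheets, changes $Q|K$ at bounded cost.

For a piece $Y$, let $\mu_Y$ be the set of isotopy classes in $\partial Y$ of the circles and the curves of $\mu$. It is a pants decomposition of each component of $\partial Y$ other than a torus. Let $k(Y,\alpha)$ be the total exponent of $u$ about $\alpha\in\mu_Y$, measured with the boundary orientation. By (T1) and (T2),
$$k(Y,\alpha)=\mathrm{tw}_\alpha\big(m(Q|\partial Y),\,m(P|\partial Y)\big)+\text{a bounded error}.$$

If $Y$ is rigid, it follows that $k(Y,\alpha)$ is bounded.

If $Y$ is a bundle piece, then $\iota$ preserves both cellulations up to $\approx$. So the twisting numbers about $\alpha$ and $\iota\alpha$ have bounded sum. There are three cases.

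- If $\iota\alpha=\alpha$, then $k(Y,\alpha)$ is bounded.
- If $\iota\alpha\notin\mu_Y$, then $\iota\alpha$ crosses $\mu_Y$, which is cheap for both cellulations. Again $k(Y,\alpha)$ is bounded.
- Otherwise $k(Y,\alpha)+k(Y,\iota\alpha)$ is bounded.

*Step 2: removing large twists.* Form a graph whose nodes are the pairs $(Y,\alpha)$, with $(Y,\alpha)$ and $(Y,\iota\alpha)$ identified in the last case above. Add a root node for the outside of $X$. Each twisting curve in a sheet with boundary gives an edge between the nodes on its two sides.

The two sides induce opposite orientations. So the exponents of $u$ form an integer flow, whose divergence is bounded at every node except the root. There is a bounded integer flow with the same divergences, supported on a spanning forest. The difference is a circulation. It defines a multitwist $u_0$ with $P|K\approx u_0(Q|K)$.

On the boundary of a rigid piece, $u_0$ is isotopic to the identity. On the boundary of a bundle piece, it is isotopic to the restriction of a product of twists along vertical annuli. So $u_0$ extends to a homeomorphism $h_0$ of $X$. This is isotopic to the identity on rigid pieces, and to a bundle automorphism on bundle pieces.

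For the last claim of the proposition, omit the root and give the outside of $X$ nodes as if it were a rigid piece.

*Step 3: the pieces.* Apply (2.3) in all pieces at once. This gives $P'\approx P$ with $P'|K=h_0(Q)|K$, and with $P'|Y\approx P|Y$ for every $Y$.

We claim that $P'|Y\approx h_0(Q)|Y$. This is clear if $Y$ is rigid. If $Y$ is a bundle piece, the two sides are $\approx$ product cellulations whose restrictions to $\partial Y$ are $\approx$ each other.

If the base is closed, it is orientable because $Y\subset S^3$, and the claim follows. Otherwise choose ideal triangulations $\sigma$ and $\sigma'$ that meet the respective base cellulations boundedly often. The vertical squares over their edges have boundaries of bounded length in the respective product cellulations. By (T2) in $\partial Y$, both $\log(2+i(\sigma,\sigma'))$ and $\mathrm{wind}(\sigma,\sigma')$ are bounded. Corollary 3.2 proves the claim.

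Finally, Corollary 3.4 makes these chains relative to $\partial Y$, so that they can be carried out in $X$. ∎

## 5. Normal surfaces

From now on, *small* means at most $2^{\mathrm{poly}(n)}$, and $\sim$ means $\sim_s$ for a small $s$. The results below invoke one another only to bounded depth, so the polynomials remain absolute.

Let $X$ be irreducible, with a triangulation $P$ having $n$ tetrahedra. A *pattern* is a union $\Gamma$ of disjoint essential edge cycles in $\partial X$ such that $\partial X-\Gamma$ is incompressible. A surface is *clean* if it misses $\Gamma$. It is *essential* if it is orientable, incompressible, boundary-incompressible relative to $\Gamma$, and has no sphere or boundary-parallel component. The pair $(X,\Gamma)$ is *simple* if it contains no essential torus and no essential clean annulus. The *weight* of a surface is its number of intersections with the edges.

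We use the following results. For (N1)–(N3) see [Ma], and [L, §2], where they are collected.

**(N1)** An essential surface can be normalised, by an isotopy preserving $\Gamma$, without increasing its weight. It has least weight if and only if each component does.

**(N2)** The normal summands of a least-weight essential surface are incompressible and boundary-incompressible. None is a sphere, a clean disc, a boundary-parallel clean annulus, or a torus parallel to a boundary component that misses $\Gamma$.

**(N3)** Fundamental surfaces have coordinates at most $2^{O(n)}$. The same holds for the fundamental solutions of any system of matching equations in $O(n)$ unknowns [HLP].

**(N4)** There are disjoint compressing discs, each a vertex surface, that cut $X$ into pieces with incompressible boundary [JT, §6].

We also use Kneser–Haken finiteness: a system of disjoint, non-parallel essential surfaces has $O(n)$ components.

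**Lemma 5.1.**

*(a) If $(X,\Gamma)$ is simple and $\Gamma$ misses the boundary tori, then every essential surface $S$ can be isotoped to have weight at most $2^{O(n)}(2|S\cap\Gamma|-\chi(S))$.*

*(b) If there is an essential clean annulus, there is one of weight $2^{O(n)}$. The same holds for tori when $\Gamma=\emptyset$.*

*Proof.* Write a least-weight surface as a sum of fundamental surfaces. The double of a clean Möbius band is an essential annulus unless $X$ is a solid torus, and the hypotheses exclude that case.

In (a), it follows from (N2) that the additive quantity $2|S\cap\Gamma|-\chi(S)$ is positive on every summand. In (b), all summands have $\chi=0$, and one of them, or its double, is the required surface. ∎

The next lemma does not need $\partial X-\Gamma$ to be incompressible.

**Lemma 5.2.** *Let $S$ be a clean two-sided normal surface of weight $w$, and let $N$ be $X$ cut along $S$. Then $P|N$ has a common refinement, of size $\mathrm{poly}(n,w)$, with a cellulation consisting of:*

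- *a submanifold $N_0$, triangulated with $O(n)$ tetrahedra so that $\Gamma$ and $\partial S$ are simplicial;*
- *product-cellulated $I$-bundles, each of which is either a component of $N$ or a* large bundle*.*

*A large bundle has base with $\chi\le-10$. It is attached to $N_0$ along one vertical annulus, whose boundary curves are essential and non-parallel in $\partial N$. If $S$ consists of $O(n)$ discs, annuli and tori, we may take $N_0=N$.*

*A normal surface of weight $w'$ in $N_0$ has weight at most $\mathrm{poly}(n)(w+1)w'$ in $P$. It is a subcomplex of a common refinement of size $\mathrm{poly}(n,w,w')$.*

*Proof.* All but $O(n)$ cells of $P|N$ lie between parallel normal discs. Glue these cells along their common vertical faces, to obtain an $I$-bundle over a surface $B$. Only $O(n)$ edges of $\partial B$ correspond to faces shared with other cells. Call these *frontier edges*. The rest of the vertical boundary lies in $\partial X$. So we may recellulate $B$ freely, provided that we keep the frontier edges.

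In a component of $B$ with frontier edges, join the boundary circles containing them by a tree. A neighbourhood of the union is planar, and its complement is attached along one curve. If this complement has $\chi\le-20$, move a subsurface with $-3\le\chi\le-1$ from it to the planar side. What remains is the base of a large bundle.

Outside these bases, the components with frontier edges have total topological complexity $O(n)$. If $S$ consists of $O(n)$ discs, annuli and tori, so does all of $B$. Deleting edges and vertices reduces this part of the base to size $O(n)$. Triangulate it, triangulate the resulting prisms linearly, and cone the other cells.

Each edge of $P|N$ in $N_0$ is now either an edge of the new cellulation or a fibre of a prism. So it meets each flat normal disc $O(1)$ times, which gives the weight bound. For the last claim, subdivide the overlay of the two cellulations of $B$ into convex cells. Then cut all the convex 3-cells by the planes of the normal discs. ∎

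**Lemma 5.3.** *There is a maximal system of disjoint, non-parallel essential clean annuli that has small weight. The same holds for tori when $\Gamma=\emptyset$.*

*Proof.* Given a system of weight $w$ that is not maximal, cut along it and apply Lemmas 5.2 and 5.1(b). If the new annulus ends on an old one, extend it along the old one to $\partial X$. After normalisation, the larger system has weight at most $2^{O(n)}(w+1)$. There are $O(n)$ steps. ∎

Call $X$ *hyperbolic* if it is not a ball, has non-empty incompressible boundary, and $(X,\emptyset)$ is simple.

**Lemma 5.4.** *A hyperbolic $X$ has a maximal system of disjoint, non-parallel closed essential surfaces with $|\chi|$ small.*

*Proof.* Given a system $F$ that is not maximal, choose a connected surface $G$ extending it, of least possible weight. Put $F\cup G$ in least-weight position. By (N1) and Lemma 5.1, $F$ has weight at most $2^{O(n)}|\chi(F)|$.

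Normal surfaces disjoint from $F$ are described by matching equations in $O(n)$ unknowns. This is because one unknown suffices for each component of the $I$-bundle in the proof of Lemma 5.2. If $G$ is fundamental for this system, then $|\chi(G)|\le2^{O(n)}(|\chi(F)|+1)$.

Otherwise $G=G_1+G_2$, with both summands disjoint from $F$. By minimising the number of intersection curves, we may take them connected. By (N2) they are incompressible. By the choice of $G$, each is parallel to a component of $F\cup\partial X$. So $|\chi(G)|\le2|\chi(F)|+O(n)$.

There are $O(n)$ steps. ∎

## 6. Balls, compression bodies and bundles

Mijatović [M1, Theorem 1.2] showed that triangulations of $S^3$ with at most $n$ tetrahedra are related by $2^{O(n^2)}$ moves. By [CL, Theorem 3.2], the same holds with interior moves for triangulations of a ball that share a standard collar. We can add such a collar by (2.3). Therefore:

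**(B)** Every cellulation of a ball of size $\mathrm{poly}(n)$ is $\sim$ a single cell.

**Lemma 6.1.** *Let $Y$ be a compression body, with a pattern $\Gamma$ on its outer boundary such that $(Y,\Gamma)$ is simple. If $P$ and $Q$ have $O(n)$ tetrahedra and $\Gamma$ is simplicial in both, then $P\sim Q$.*

**Lemma 6.2.** *Let $Y$ be an $I$-bundle over a torus or a surface with $\chi<0$. Let $\Gamma$ consist of one or more cores of each vertical boundary annulus. Let $P$ be a small cellulation containing $\Gamma$, made of a triangulated part with $O(n)$ tetrahedra and of product-cellulated sub-bundles attached along annuli. Then $P\sim$ a product cellulation.*

The logical order is Lemma 6.1 for handlebodies, then Lemma 6.2, then Lemma 6.1 in general.

*Proof of Lemma 6.1.* Consider disc systems that cut $Y$ into balls and collars of the inner boundary. Choose one, $D$, that minimises $|D\cap\Gamma|$ and has no clean discs. By (N4), $|D\cap\Gamma|$ is small. No disc of $D$ is redundant, so there are $O(n)$ of them.

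The system $D$ is boundary-incompressible. Otherwise a boundary-compression would split a disc into two discs that meet $\Gamma$, and create an extra complementary ball. We could then discard a disc, contradicting minimality.

The graph $\Gamma\cup\partial D$ is a cellulation of the outer boundary. An essential curve missing it would bound a clean disc or a clean spanning annulus.

Let $C(D)$ be the cellulation with this outer boundary, with the discs of $D$ as faces, with each complementary ball a single cell, and with each collar a product. It suffices to prove that $P\sim C(D)$.

The system $D$ has a representative of small weight. This is Lemma 5.1(a), unless $Y$ is a solid torus. In that case, take the meridian disc from (N4) and remove its bigons with $\Gamma$. Each removal adds $O(n)$ to the weight.

Cut along $D$, and refine so that the cellulation is simplicial. By Lemma 5.2, each component is $\sim$ a triangulation with $O(n)$ tetrahedra. By (B), each ball is $\sim$ a single cell. By Lemma 6.2, each collar is $\sim$ a product, and hence $\sim$ the product over its own outer cellulation.

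Corollary 3.4 makes these chains relative to the outer boundaries of the components. The homeomorphisms it introduces are isotopic to the identity rel those boundaries, by Alexander's trick and [W, Lemma 3.5]. Deleting the remaining extra edges and walls gives $C(D)$. ∎

*Proof of Lemma 6.2.* Apply Lemma 5.3 in the triangulated part. The resulting annuli are vertical up to isotopy [W]. Together with the attaching annuli and $\partial Y$, they form a partition $K$.

Choose a product cellulation $Q$, refined to contain $K$, that agrees with $P$ on the given sub-bundles and has size $O(n)$ elsewhere. The other pieces are simple handlebodies. So all pieces are rigid, by Lemma 5.2 and the handlebody case of Lemma 6.1.

Proposition 4.1 gives $P\sim h(Q)$. Since $h$ preserves the horizontal boundary, it is isotopic to a bundle automorphism [W]. ∎

## 7. Hyperbolic pieces

**Theorem 7.1.** *If $X$ is hyperbolic and $P,Q$ are triangulations with at most $n$ tetrahedra, then $P\sim Q$.*

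*Proof.* In *Case A*, $X$ has no closed essential surface. In *Case B*, it has one. We treat the cases in parallel, but Case B uses the result of Case A.

*Step 1: the surface.* We choose an essential surface $S$, with $|\chi(S)|$ small, none of whose components is a fibre of a bundle or semi-bundle structure. In Case B, take the system from Lemma 5.4.

In Case A, $S$ is connected and has boundary. If $\partial X$ consists of two or more tori, [M2, Proposition 4.1] provides such a surface, as a sum of at most two fundamental surfaces. If $\partial X$ is one torus and $X$ fibres, then $X$ is a knot exterior, and [M2, Proposition 4.2] provides one with at most $2^{40n}$ normal discs. Both results rest on work of Culler and Shalen.

In the remaining cases $X$ does not fibre. Take a surface dual to a non-trivial integral cohomology class, represented by a cocycle with entries $2^{O(n)}$. Compress and boundary-compress it, and keep a non-separating component.

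By Lemma 5.1, $S$ has small weight in each of $P$ and $Q$. Let $N$ be the closure of $X-(S\times I)$, with pattern $\Gamma=\partial S\times\partial I$.

*Step 2: the partition.* Take the frontier annuli of the characteristic submanifold of $(N,\partial N-\Gamma)$ [JS], discarding boundary-parallel and repeated ones. The resulting system $\mathcal A$ can be isotoped off any system of disjoint essential clean annuli. Since $X$ is atoroidal, $\mathcal A$ cuts $N$ into pieces of three kinds:

- essential $I$-bundles over surfaces with $\chi<0$;
- collars of boundary tori of $X$;
- other pieces, which are simple.

Apply Lemma 5.2 to $P$, and take a small maximal annulus system in $N_0$. Isotope $\mathcal A$ off this system and off the large bundles. Each annulus of $\mathcal A$ is then boundary-parallel in a complementary region of the maximal system. So $\mathcal A$ has a representative of small weight.

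In each collar piece, add to $\mathcal A$ one clean spanning annulus, ending on a chosen complementary annulus of the circles. It is unique up to isotopy, and it cuts the piece into a solid torus. It has small weight, by Lemmas 5.2 and 5.1(b) and a slide along the boundary.

The same arguments apply to $Q$. After small refinements and an isotopy, both cellulations therefore contain the partition
$$K=\partial X\cup(S\times\partial I)\cup\mathcal A.$$

*Step 3: the pieces.* The components of $S\times I$ are bundle pieces. A large bundle contains essential annuli and has non-abelian fundamental group, so up to isotopy it is a sub-bundle of one of the $I$-bundles in $N$. By Lemmas 5.2 and 6.2, these $I$-bundles are bundle pieces too.

Every other piece $Y$ is simple. Both $P|Y$ and $Q|Y$ are $\sim$ triangulations with $O(n)$ tetrahedra in which the circles are simplicial. We show that $Y$ is rigid.

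Let $X'$ be $X$ in Case A, and the component of $N$ containing $Y$ in Case B. Then $X'$ has no closed essential surface. If $Y=X'$, we are in Case B, and Case A applies to $Y$.

Otherwise $Y$ is obtained from $X'$ by cutting along essential surfaces with boundary. A closed incompressible surface in $Y$ cuts off a collar of a component of $\partial X'$. None of the cutting surfaces can lie in this collar, so the collar lies in $Y$.

Now maximally compress a component of $\partial Y$ that contains circles. By the previous paragraph, $Y$ is a compression body with all its circles on the outer boundary. Lemma 6.1 shows that $Y$ is rigid.

No component of $N$ is an $I$-bundle over a closed surface. Hence every closed sheet borders a rigid piece.

*Step 4: a cheap pants decomposition.* Let $s$ be a small bound for all sizes and costs so far. Start with a multicurve $\mu$, cheap for both $P$ and $Q$, that is a pants decomposition of each sheet with $\chi<0$ bordering a rigid piece.

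Suppose that $\mu$ is $T$-cheap for both, and is not yet a pants decomposition of all sheets with $\chi<0$. Consider the components $Z$ of the sheets cut along $\mu$ that maximise
$$\xi(Z)=3\,\mathrm{genus}(Z)-3+|\partial Z|.$$
They border only bundle pieces.

*Claim.* For some such $Z$ and some adjacent piece $Y$, the multicurve $\iota(\mu_Y)$ cannot be isotoped off $Z$.

Suppose not. By maximality, $\iota(Z)$ is then always isotopic to another such component. So we obtain a sequence of copies of $Z$, in which consecutive terms are joined by sub-bundles lying alternately in $S\times I$ and in $N$. The sequence can stop only at $\partial X$.

Lift the sequence to the universal cover. All its terms have the same non-abelian stabiliser $H$. The fibres in $N$ are essential arcs, so the sequence follows a geodesic in the tree dual to $S$.

Suppose the sequence stops in both directions. Then $H$ stabilises two different components of the preimage of $\partial X-\partial S$. As $H$ is not cyclic, these lie in different boundary planes. The annulus theorem gives an essential annulus in $X$, which is a contradiction.

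Otherwise the sequence is periodic in $X$. Some deck transformation then translates along the geodesic and normalises $H$. So $H$ has infinite index in its normaliser.

Give the interior of $X$ a geometrically finite hyperbolic structure. No component of $S$ is a fibre or semi-fibre, so by theorems of Thurston and Bonahon their fundamental groups are geometrically finite. So are their finitely generated subgroups, including $H$ (see [Ca]). A non-elementary geometrically finite subgroup has finite index in its normaliser. This contradiction proves the claim.

By (C1)–(C3), the multicurves $\mu_Y$, $\iota(\mu_Y)$ and $\partial Z$ are $(T+\mathrm{poly}(s))$-cheap in $\partial Y$, for both $P$ and $Q$. By (C4) and the claim, we can add a new curve in $Z$ to $\mu$, increasing $T$ by $\mathrm{poly}(s)$. After $O(s)$ additions, $\mu$ is a pants decomposition that is $\mathrm{poly}(s)$-cheap for both.

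*Step 5: conclusion.* Proposition 4.1 gives $P\sim h(Q)$. The map $h$ preserves orientation and is the identity on a pair of pants in $S$.

By Mostow rigidity, applied to the structure with geodesic boundary, $h$ is homotopic to an isometry. A lift of this isometry centralises a non-elementary group, and so is trivial. By [W], $h$ is isotopic to the identity. ∎

## 8. Proof of Theorem 1

Put $n=p+q$. It suffices to show that $P\sim h(Q)$ with $h$ as in (a), and with $h|\partial M$ isotopic to the identity when $P$ and $Q$ agree on $\partial M$. Lemma 2.1 then gives (a). Corollary 3.4 and Lemma 2.1 give (b). After two barycentric subdivisions, we may assume that $P$ and $Q$ are simplicial.

*The solid torus.* Choose a non-meridional essential edge cycle as pattern. The proof of Lemma 6.1 reduces each triangulation to a cellulation whose only interior face is a meridian disc. Delete boundary edges, leaving the meridian and one arc. The result is unique up to orientation-preserving homeomorphism. If $P$ and $Q$ agree on $\partial M$, then Lemma 6.1 gives $P\sim Q$ directly.

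*The manifold $T^2\times I$.* Lemma 6.2 reduces both triangulations to products. Their bases reduce to a single square, which is unique up to orientation-preserving homeomorphism. If $P$ and $Q$ agree on $\partial M$, then the two bases are $\sim$, so $P\sim Q$.

*The general case.* A maximal system of essential tori contains the JSJ tori $\mathcal T$. So $\mathcal T$ has small weight in both triangulations, by Lemma 5.3. Remove $\mathcal T\times I$. By Lemma 5.2, each JSJ piece acquires two triangulations with $O(n)$ tetrahedra.

A Seifert piece has planar base, because $S^3$ contains no Klein bottle and no non-separating torus. Its essential annuli are vertical. Lemma 5.3 gives systems $\mathcal A_P$ and $\mathcal A_Q$ of $O(n)$ annuli that cut it into solid tori, of small weight in $P$ and $Q$ respectively.

By [MSTW], two systems of $O(n)$ disjoint arcs in a planar surface can be made to cross $\mathrm{poly}(n)$ times, by applying to one of them a homeomorphism that fixes the boundary. Apply this to the base, with discs about the cone points removed. The homeomorphism lifts to a homeomorphism $g$ of the piece that fixes its boundary.

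Now $\mathcal A_P$ cuts $g(\mathcal A_Q)$ into $\mathrm{poly}(n)$ vertical annuli, each of which is boundary-parallel in its solid torus. So $g(\mathcal A_Q)$ has a representative of small weight in $P$.

Do this in every Seifert piece, and replace $Q$ by its image. After small refinements and an isotopy, $P$ and $Q$ contain the partition formed by $\partial M$, $\mathcal T\times\partial I$ and the annuli $g(\mathcal A_Q)$. All of its pieces are rigid:

- The hyperbolic pieces are rigid by Theorem 7.1.
- The solid tori are rigid by Lemmas 5.2 and 6.1.
- On a piece $T\times I$, both cellulations refine products, so it suffices to compare the bases. If $T$ borders a hyperbolic piece, they are $\sim$ by Theorem 7.1. Otherwise the fibre slopes on the two sides are distinct, and both have small length in both cellulations. So the two bases can be overlaid with small size.

Proposition 4.1, including its last claim, completes the proof. ∎

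## References

- [Ca] R. Canary, A covering theorem for hyperbolic 3-manifolds and its applications, *Topology* 35 (1996).
- [CHM] É. Colin de Verdière, A. Hubard, A. de Mesmay, Discrete systolic inequalities and decompositions of triangulated surfaces, *Discrete Comput. Geom.* 53 (2015).
- [CL] A. Coward, M. Lackenby, An upper bound on Reidemeister moves, *Amer. J. Math.* 136 (2014); arXiv:1104.1882.
- [CoL] D. Cooper, D. Long, Virtually Haken Dehn-filling, *J. Differential Geom.* 52 (1999).
- [EN] J. Erickson, A. Nayyeri, Tracing compressed curves in triangulated surfaces, *Discrete Comput. Geom.* 49 (2013).
- [H] A. Hatcher, On triangulations of surfaces, *Topology Appl.* 40 (1991).
- [HLP] J. Hass, J. Lagarias, N. Pippenger, The computational complexity of knot and link problems, *J. ACM* 46 (1999).
- [JS] W. Jaco, P. Shalen, Seifert fibered spaces in 3-manifolds, *Mem. Amer. Math. Soc.* 21 (1979).
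- [JT] W. Jaco, J. Tollefson, Algorithms for the complete decomposition of a closed 3-manifold, *Illinois J. Math.* 39 (1995).
- [KR] T. Kalelkar, S. Raghunath, Bounds on Pachner moves and systoles of cusped 3-manifolds, arXiv:2007.02781.
- [Ku] G. Kuperberg, Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization, *Pacific J. Math.* 301 (2019).
- [L] M. Lackenby, A polynomial upper bound on Reidemeister moves for each link type, arXiv:2602.09923.
- [LY] M. Lackenby, M. Yazdi, Bounds for the number of moves between pants decompositions, and between triangulations, arXiv:2401.14233.
- [M1] A. Mijatović, Simplifying triangulations of $S^3$, *Pacific J. Math.* 208 (2003); arXiv:math/0008107.
- [M2] A. Mijatović, Simplicial structures of knot complements, *Math. Res. Lett.* 12 (2005). Numbering follows the arXiv version.
- [Ma] S. Matveev, *Algorithmic Topology and Classification of 3-Manifolds*, Springer, 2003.
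- [MM] H. Masur, Y. Minsky, Geometry of the complex of curves II, *Geom. Funct. Anal.* 10 (2000).
- [Mo] L. Mosher, Hyperbolic extensions of groups, *J. Pure Appl. Algebra* 110 (1996).
- [MSTW] J. Matoušek, E. Sedgwick, M. Tancer, U. Wagner, Untangling two systems of noncrossing curves, *Israel J. Math.* 212 (2016).
- [W] F. Waldhausen, On irreducible 3-manifolds which are sufficiently large, *Ann. of Math.* 87 (1968).
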